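# A rigid Čech–Stone remainder, and the remainders of open manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a closed connected subset of the plane whose Čech–Stone remainder has no autohomeomorphism except the identity. This refutes the Coskey–Farah conjecture that, under CH, the corona of every separable nonunital C\*-algebra has nontrivial automorphisms. We also prove in ZFC that open manifolds of dimension at least two have homeomorphic remainders if and only if they are homeomorphic near infinity.

## 1. Introduction

Let $X,Y$ be noncompact locally compact Polish spaces, and write $X^*=\beta X\setminus X$. Call a set *bounded* if it is relatively compact. A homeomorphism $X^*\to Y^*$ is *trivial* if it is the map $h^*$ induced by a homeomorphism $h:X\setminus K\to Y\setminus L$, where $K,L$ are compact and $h,h^{-1}$ preserve boundedness in $X$ and $Y$.

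The subject has been guided by an expected dichotomy [FGVV]: forcing axioms make every such homeomorphism trivial, while CH always produces nontrivial ones. Vignati [V2] proved the first half from $\mathrm{OCA_T}+\mathrm{MA}$. The second half is the commutative case of the following conjecture.

**Conjecture** (Coskey–Farah [CF, Conjecture 1.2]). *CH implies that the corona of every separable nonunital C\*-algebra has nontrivial automorphisms.*

The conjecture has been confirmed for:

- $\mathbb N$, by Rudin [R], and $[0,\infty)$, by Yu (see [H]);
- the compact operators [PW], and all simple or stable algebras [CF];
- spaces exhausted by compact sets whose boundaries have bounded finite size [FS];
- all noncompact manifolds [V1].

See [F] for a recent account.

A closely related problem asks which autohomeomorphisms of $\mathbb N^*$ are induced by those of a larger remainder. For $\mathbb M=\mathbb N\times[0,1]$, Dow [D] found a model in which $\mathbb N^*$ has nontrivial autohomeomorphisms but $\mathbb M^*$ induces only trivial ones. Brian, Dow and Hart [BDH] showed that under CH all of them are induced. They deduced that under CH the space $[0,\infty)^*$ has an order-reversing autohomeomorphism.

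We show that Dow's conclusion has a ZFC counterpart as soon as there is enough room to escape to infinity. **All results below are theorems of ZFC.**

**Theorem A.** *There is a closed, unbounded, connected, locally connected set $X_0\subseteq\mathbb R^2$ such that the identity is the only autohomeomorphism of $X_0^*$. Moreover, every countable group is isomorphic to $\operatorname{Homeo}(X^*)$ for some connected locally compact Polish space $X$.*

Thus the corona $C(X_0^*)$ of $C_0(X_0)$ has exactly one automorphism. The Coskey–Farah conjecture is false, whichever definition of triviality is used.

An *open manifold* is a second countable topological manifold with no boundary and no compact component.

**Theorem B.** *Let $M,N$ be open manifolds with $\dim M\ge2$, and let $\Psi:M^*\to N^*$ be a homeomorphism. For every countable $\mathcal F\subseteq C(N^*)$ there is a trivial homeomorphism $h^*:M^*\to N^*$ with $f\circ\Psi=f\circ h^*$ for all $f\in\mathcal F$. In particular, $M^*\cong N^*$ if and only if there is a trivial homeomorphism between them.*

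The last assertion was known under $\mathrm{OCA_T}+\mathrm{MA}$ [V2]. Under CH, $\Psi$ itself need not be trivial [V1], and the order-reversing map of [BDH] shows that the first assertion fails in dimension one.

Both results rest on a lifting theorem, Theorem 3.4. Its idea is simple. The clopen algebra of $\mathbb M^*$ is $\mathcal P(\mathbb N)/\mathrm{Fin}$, but the clopen algebra of $(\mathbb N\times[0,\infty))^*$ is $\mathcal P(\mathbb N)$, and all automorphisms of the latter are permutations. So joining the points of a closed discrete set to infinity along separate routes forces a homeomorphism of remainders to act trivially on their indices.

## 2. Preliminaries

From now on, a *space* is noncompact, locally compact, locally connected, separable and metrizable. We use metrics whose closed balls are compact. A connected open set $U$ in a space is arcwise connected, and each compact subset of $U$ lies in the interior of a continuum contained in $U$.

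For $A\subseteq X$, put $A^*=\operatorname{cl}_{\beta X}A\setminus X$. Normality of $X$ and $\beta X$ gives the following standard facts.

**(F1)** For closed $A,B$, we have $(A\cap B)^*=A^*\cap B^*$, and $A^*\subseteq B^*$ if and only if $A\setminus B$ is bounded.

**(F2)** If $A$ is closed and $A\subseteq\operatorname{int}B$, then $A^*\subseteq\operatorname{int}_{X^*}B^*$. If $F\subseteq G\subseteq X^*$ with $F$ closed and $G$ open, there are closed sets $Z\subseteq\operatorname{int}Z'$ in $X$ with $F\subseteq Z^*$ and $Z'^*\subseteq G$. In particular, each nonempty open subset of $X^*$ contains $W^*$ for some unbounded open $W$.

A *family* $A=(A_i)_{i\in I}$ is a countable, locally finite, indexed family of bounded sets. It is *discrete* if the closures $\overline{A_i}$ are pairwise disjoint. "Almost all" means all but finitely many, and we freely ignore finitely many indices. For $S\subseteq I$ and a free ultrafilter $u$ on $I$, put
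$$A_S=\bigcup_{i\in S}A_i,\qquad A_u=\bigcap_{S\in u}A_S^*.$$
Then $A_S^*=\bigcup_{u\ni S}A_u$. A sequence $(x_i)$ is *divergent* if it tends to infinity. We regard it as a family of singletons, so $x_u$ is its $u$-limit.

**(F3)** If $A$ is a discrete family of continua, then each $A_u$ is a continuum, and $S\mapsto A_S^*$ is an isomorphism of $\mathcal P(I)/\mathrm{Fin}$ onto the clopen algebra of $A_I^*$.

Indeed, a real function on $\beta X$ that omits $1/2$ on $A_u$ omits it on $A_S$ for some $S\in u$. It therefore stays on the same side of $1/2$ on $u$-most $A_i$. So the fibres $A_u$ of the natural map $A_I^*\to I^*$ are connected, and (F3) follows.

Given a homeomorphism $\Psi:X^*\to Y^*$, **we identify $X^*$ with $Y^*$ through $\Psi$**. For an autohomeomorphism, $Y$ is a second copy of $X$. If $A,B$ are families with the same index set, each lying in $X$ or in $Y$, write
$$A\preceq B\quad\text{if}\quad A_S^*\subseteq B_S^*\ \text{ for all }S.$$
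This relation is transitive and is preserved by finite-to-one reindexing.

**Lemma 2.1.**

(a) *If $A\preceq B$ and both lie in the same space, then $A_i\subseteq\overline{B_i}$ for almost all $i$.*

(b) *If the $A_i$ are nonempty, $A\preceq B$, $A\preceq C$, and $B,C$ lie in the same space, then $\overline{B_i}\cap\overline{C_i}\ne\emptyset$ for almost all $i$.*

(c) *If every infinite set of indices has an infinite subset on which $A\preceq B$, then $A\preceq B$.*

*Proof.* An infinite set of indices can be *thinned* so that sets with different indices have disjoint closures. For (a) and (b), thin an infinite set of counterexamples and apply (F1).

For (c), suppose $A_S^*\not\subseteq B_S^*$. In the compactification containing $A$, choose an open set that meets $A_S^*$ and whose closure misses $B_S^*$. It meets $A_i$ for infinitely many $i\in S$, and $A\preceq B$ fails on every infinite set of these indices. ∎

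We often use the following *selection principle*. If, for every selection $x_i\in P_i$, a statement about $(i,x_i)$ holds for almost all $i$, then for almost all $i$ it holds for every $x\in P_i$.

We also use two classical theorems.

**The $n$-arc theorem** ([W]; see also [T, Theorem 1]). Let $P,Q$ be disjoint closed subsets of a locally compact, locally connected, separable metric space $O$. Suppose that, whenever $|F|<n$, some component of $O\setminus F$ meets both $P$ and $Q$. Then $O$ contains $n$ disjoint arcs from $P$ to $Q$.

**Ostrand's theorem** [O]. Every open cover of a finite-dimensional metric space has an open refinement that is a finite union of discrete collections.

## 3. The lifting theorem

**Definition.** A space $X$ is *thick* if for every compact $K$ there is a compact $L\supseteq K$ with the following property: for every finite $F$, each point outside $L\cup F$ lies in an unbounded component of $X\setminus(K\cup F)$.

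Open manifolds of dimension at least two are thick. Take a compact neighbourhood $K'$ of $K$. Each bounded component of the complement of $K$ either lies in $K'$ or meets $\partial K'$, and only finitely many meet $\partial K'$. So some compact $L$ contains them all. The unbounded components remain connected when finitely many points are removed.

Fix spaces $X,Y$ and a homeomorphism $\Psi:X^*\to Y^*$. The first lemma extends [D, Theorem 1.5] and does not need thickness.

**Lemma 3.1.** *Let $(U_i)_{i\in I}$ be a discrete family of open sets in $X$, and let $A_i\subseteq U_i$ be continua. There are a discrete family of continua $(B_j)_{j\in J}$ in $Y$ and an isomorphism $\varphi:\mathcal P(I)/\mathrm{Fin}\to\mathcal P(J)/\mathrm{Fin}$ such that*
$$A_S^*\subseteq B_{\varphi S}^*\subseteq U_S^*\qquad(S\subseteq I).$$

*Proof.* Choose continua $A_i',A_i''\subseteq U_i$ with $A_i\subseteq\operatorname{int}A_i'$ and $A_i'\subseteq\operatorname{int}A_i''$. By (F2) there are closed sets $Z_0,Z_1,Z_2\subseteq Y$ with $Z_1\subseteq\operatorname{int}Z_2$ and
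$$A_I^*\subseteq Z_0^*\subseteq (A'_I)^*\subseteq Z_1^*\subseteq Z_2^*\subseteq (A''_I)^*.$$
Cover $Z_1$ by a family of continua in $Z_2$, each with nonempty interior, and let $Z$ be their union.

The intersection graph of this family has no infinite component. Otherwise it contains an infinite simple path. Let $R$ be the union of the continua on this path. Then $R^*$ is connected, being the decreasing intersection of the closures of the tails. It has nonempty interior by (F2), so it contains $W^*$ for some unbounded open $W\subseteq X$. Since $W^*\subseteq(A''_I)^*$, the set $W$ meets infinitely many $A_i''$. Splitting these indices into two infinite sets disconnects $R^*$, a contradiction.

So the components of $Z$ form a discrete family of continua. Let $(B_j)_{j\in J}$ list those that meet $Z_0$. By (F1), $Z_0^*\subseteq B_J^*$. Using (F3), define a homomorphism $\varphi$ by
$$B_{\varphi S}^*=B_J^*\cap(A''_S)^*.$$
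The required inclusions hold, and they show that $\varphi$ is injective.

For surjectivity, let $T\subseteq J$. Since $B_T^*$ is clopen in $Z^*$, we have $B_T^*\cap(A'_I)^*=(A'_S)^*$ for some $S$. Then
$$(Z_0\cap B_T)^*\subseteq B_{\varphi S}^*,\qquad (Z_0\cap B_{J\setminus T})^*\subseteq B_{\varphi(I\setminus S)}^*.$$
Every $B_j$ meets $Z_0$, so $\varphi S=T$ modulo finite sets. ∎

Equations between index sets will be understood modulo finite sets. An *almost bijection* is a bijection between cofinite subsets, and an isomorphism induced by one is *trivial*. Note that if a finite-to-one map $p$ induces an isomorphism $S\mapsto p^{-1}S$, then $p$ is an almost bijection. Injectivity of the isomorphism makes the range of $p$ cofinite, and surjectivity makes almost all fibres singletons.

**Lemma 3.2.** *Let $(A,U,B,\varphi)$ and $(\tilde A,\tilde U,\tilde B,\tilde\varphi)$ be as in Lemma 3.1, with index sets $I,J$ and $\tilde I,\tilde J$. Suppose that $I_0\subseteq I$ and that $p:I_0\to\tilde I$ is a bijection with $U_i\subseteq\tilde A_{p(i)}$. Then there is an almost bijection $p':\varphi I_0\to\tilde J$ such that $\varphi(p^{-1}S)=p'^{-1}(\tilde\varphi S)$ for all $S\subseteq\tilde I$.*

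*Proof.* We have
$$B^*_{\varphi(p^{-1}S)}\subseteq U^*_{p^{-1}S}\subseteq\tilde A_S^*\subseteq\tilde B^*_{\tilde\varphi S}.$$
Taking $S=\tilde I$ shows that, for almost all $j\in\varphi I_0$, the continuum $B_j$ lies in a unique $\tilde B_{p'(j)}$. The map $p'$ is finite-to-one. The same inclusions give $\varphi(p^{-1}S)\subseteq p'^{-1}(\tilde\varphi S)$ for every $S$, and complementation gives equality. Thus $p'$ induces an isomorphism, so it is an almost bijection. ∎

The next lemma is the source of rigidity.

**Lemma 3.3.** *Let $T=D\times\omega$, with $D$ countable, and let $\sigma(d,n)=(d,n+1)$. Let $\theta:\mathcal P(T)/\mathrm{Fin}\to\mathcal P(T')/\mathrm{Fin}$ be an isomorphism. Suppose that an injection $\sigma'$ from a cofinite subset of $T'$ into $T'$ satisfies $\theta(\sigma S)=\sigma'(\theta S)$ for all $S$. Then $\theta$ is trivial on $D\times\{0\}$.*

*Proof.* The hypothesis also gives $\theta(\sigma^{-1}S)=\sigma'^{-1}(\theta S)$. Call $S$ *invariant* if $\sigma^{-1}S=S$ modulo finite sets. Equivalently, only finitely many pairs $\{t,\sigma t\}$ have exactly one member in $S$. Define invariance in $T'$ in the same way.

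The invariant classes in $T$ are represented uniquely by the sets $E\times\omega$ with $E\subseteq D$. Hence the invariant classes in $T'$ also form an algebra isomorphic to $\mathcal P(D)$.

Each orbit of $\sigma'$ is finite, one-sided infinite, or two-sided infinite. Every one-sided orbit, and each half of a two-sided orbit, is an atom of this algebra. So some invariant set almost contains every forward half of a two-sided orbit and is almost disjoint from every backward half. This set splits every two-sided orbit, so there are only finitely many such orbits. After deleting finitely many points from the domain of $\sigma'$, there are none.

The union of the finite orbits is invariant. It contains no atom, because an infinite invariant subset of it is almost a union of infinitely many orbits and can be split. This union is therefore finite.

It follows that the invariant classes in $T'$ are exactly the unions of infinite orbits. We may label these orbits $R_d$, $d\in D$, so that $\theta(E\times\omega)=\bigcup_{d\in E}R_d$ for every $E$. With $D'=\theta(D\times\{0\})$, we get
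$$\theta(E\times\{0\})=D'\cap\bigcup_{d\in E}R_d.$$
So the restriction of $\theta$ is induced by the finite-to-one map that sends a point of $D'$ to the label of its orbit. ∎

**Theorem 3.4 (Lifting theorem).** *Suppose that $X$ is thick. Let $(U_i)_{i\in I}$ be a discrete family of open sets in $X$, and let $A_i\subseteq U_i$ be continua. Then there are a discrete family of connected open sets $V_i\subseteq Y$ and continua $B_i\subseteq V_i$, with the same indices, such that*
$$A\preceq B\preceq V\preceq U.$$

*Proof.* Assume that $I$ is infinite. Enlarge the $A_i$ inside $U_i$ so that they have interior points $d_i$, and put $D=\{d_i:i\in I\}$. We first show that the isomorphism $\varphi$ of Lemma 3.1 is trivial.

*Step 1: routes to infinity.* We construct increasing compact sets $K_m$ whose interiors cover $X$, and increasing compact sets $L_m$ witnessing thickness for $K_m$. We also construct finite sets $T_m\subseteq X\setminus L_m$ and, for $t\in T_m$, an arc $e_t$ from $t$ to a point $\sigma(t)$.

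Choose $K_0,L_0$, discard the finitely many $d_i$ in $L_0$, and put $T_{-1}=\emptyset$. At stage $m$, choose $K_{m+1}$ to contain all arcs from stages before $m$, and choose $L_{m+1}$. Put
$$T_m=\sigma(T_{m-1})\cup\bigl(D\cap(L_{m+1}\setminus L_m)\bigr).$$
Take a bounded open set $G\supseteq L_{m+1}\cup T_0\cup\dots\cup T_m$ whose boundary misses $D$.

A set $F$ with $|F|<|T_m|$ omits a point of $T_m$. By thickness, the component of this point in $X\setminus(K_m\cup F)$ meets $X\setminus G$. The $n$-arc theorem therefore gives disjoint arcs $e_t\subseteq X\setminus K_m$, for $t\in T_m$, from $t$ to $X\setminus G$. Truncate them so that their endpoints $\sigma(t)$ lie in $\partial G$. This completes stage $m$.

The sets $T_m$ are pairwise disjoint, and $T=\bigcup_mT_m$ is closed and discrete. The map $\sigma:T\to T\setminus D$ is a bijection that raises the stage by one. So $(T,\sigma)$ is a copy of $D\times\omega$ with its shift.

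Arcs whose stages differ by at least two are disjoint. Hence the arcs of even stage form a discrete family, and so do the arcs of odd stage. Arcs of consecutive stages may cross; this will not matter.

*Step 2: transport.* Enlarge each $e_t$ to a continuum $E_t$ containing it in its interior, keeping the even and odd families discrete. Choose a discrete family of open sets $O_t\ni t$ with
$$O_t\cup O_{\sigma(t)}\subseteq E_t,\qquad O_{d_i}\subseteq A_i.$$

Apply Lemma 3.1 to $\{t\}\subseteq O_t$, obtaining $\theta:\mathcal P(T)/\mathrm{Fin}\to\mathcal P(T')/\mathrm{Fin}$. Apply it also to the even and to the odd $E_t$, with any discrete families of neighbourhoods. The direct sum of these last two isomorphisms is an isomorphism $\chi:\mathcal P(T)/\mathrm{Fin}\to\mathcal P(T'')/\mathrm{Fin}$.

Apply Lemma 3.2 to the maps $t\mapsto t$ and $\sigma(t)\mapsto t$, separately for the two parities. We obtain almost bijections $p:T'\to T''$ and $q:\theta(T\setminus D)\to T''$ with
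$$\theta S=p^{-1}(\chi S),\qquad\theta(\sigma S)=q^{-1}(\chi S).$$
Thus $\sigma'=q^{-1}p$ satisfies the hypothesis of Lemma 3.3, and $\theta$ is trivial on $D$. Lemma 3.2, applied to $d_i\mapsto i$, now shows that $\varphi$ is trivial. After reindexing, $A\preceq B\preceq U$.

*Step 3: the sets $V_i$.* Carry out the argument above with smaller open sets whose closures lie in the $U_i$. Then $B_I^*\subseteq\operatorname{int}U_I^*$. By (F1) and (F2), there is a discrete family of connected open sets $V_i\supseteq B_i$ with $V_I^*\subseteq U_I^*$. By (F3), $V_I^*\cap U_S^*=V_{S'}^*$ for some $S'$. This set contains $B_S^*$ and misses $B_{I\setminus S}^*$, so $S'=S$. Hence $V\preceq U$. ∎

For example, *an autohomeomorphism of $\mathbb M^*$ that extends to an autohomeomorphism of $(\mathbb R^2)^*$ induces a trivial autohomeomorphism of $\mathbb N^*$.* To see this, take $A_i=\{i\}\times[0,1]$. Almost every $A_j$ lies in some $B_{p(j)}$, and $\Psi(A_S^*)=A^*_{p^{-1}S}$.

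**Corollary 3.5.** *Let $X$ be thick and finite-dimensional. Let $U$ be any family of open sets in $X$, and let $A_i\subseteq U_i$ be compact. Then there are a family of open sets $V_i\subseteq Y$ and compact sets $B_i\subseteq V_i$ with $A\preceq B\preceq V\preceq U$.*

*Proof.* If $U$ is discrete, cover each $A_i$ by finitely many disjoint continua in $U_i$. Apply Theorem 3.4 to all these continua, with small neighbourhoods, and take finite unions.

In general, Ostrand's theorem gives an open cover $(O_k)$ that is a finite union of discrete families and is so fine that $O_k\subseteq U_i$ whenever $O_k$ meets $A_i$. Shrink it to a compact cover $(C_k)$. The discrete case gives $C\preceq B'\preceq V'\preceq O$. Let $B_i$ and $V_i$ be the unions of the $B'_k$ and $V'_k$, respectively, over those $k$ for which $C_k$ meets $A_i$. ∎

## 4. Proof of Theorem A

Let $\operatorname{ord}(x)$ be the supremum, over connected open neighbourhoods $W$ of $x$, of the number of components of $W\setminus\{x\}$. Every such component accumulates at $x$, so shrinking $W$ does not decrease their number.

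**Proposition 4.1.** *Let $X$ be thick and let $\Psi:X^*\to Y^*$ be a homeomorphism. Let $(a_i)$ be a divergent sequence of distinct points of $X$, and let $k_i$ be integers with $3\le k_i\le\operatorname{ord}(a_i)$. Then there is a divergent sequence $(b_i)$ of distinct points of $Y$ such that $\Psi(a_u)=b_u$ for all $u$, and $\operatorname{ord}(b_i)\ge k_i$ for almost all $i$.*

*Proof.* Choose a discrete family of connected open sets $W_i\ni a_i$ and distinct components $W_{il}$, $l<k_i$, of $W_i\setminus\{a_i\}$. Choose continua $A_i$ and open sets $U_i$ with $a_i\in\operatorname{int}A_i$ and $A_i\subseteq U_i\subseteq\overline{U_i}\subseteq W_i$. Theorem 3.4 gives $A\preceq B\preceq V\preceq U$.

Choose nonempty open sets $C_{il}$ with closures in $A_i\cap W_{il}$. A second application of Theorem 3.4, indexed by the pairs $(i,l)$, gives distinct points $y_{il}\in Y$ with $(y_{il})\preceq(C_{il})$. By Lemma 2.1(a), $y_{il}\in B_i$ for almost all pairs. Call a continuum in $V_i$ a *link* if it contains two of the points $y_{il}$.

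*Claim.* For every selection of links $P_i\subseteq V_i$, we have $(a_i)\preceq P$.

Suppose that $P_i$ contains $y_{i,l(i)}$ and $y_{i,l'(i)}$, where $l(i)\neq l'(i)$. Write $\overline{U_i}=G_i\cup H_i$, where
$$G_i=(\overline{U_i}\cap W_{i,l(i)})\cup\{a_i\},\qquad H_i=\overline{U_i}\setminus W_{i,l(i)}.$$
These compact sets meet only at $a_i$. The continuum $P_u\subseteq U_u$ lies in $G_I^*\cup H_I^*$. It meets both sets, at the $u$-limits of the two selected sequences. So it meets $G_I^*\cap H_I^*=\{a_i:i\in I\}^*$. The only point of this set in $U_u$ is $a_u$. This proves the claim.

Take an arc $\alpha\subseteq V_i$ from $y_{i0}$ to $y_{i1}$. Take a possibly degenerate arc $\beta\subseteq V_i$ from $y_{i2}$ that meets $\alpha$ only at its endpoint $b_i$. The three links
$$\alpha,\qquad\alpha[y_{i0},b_i]\cup\beta,\qquad\alpha[b_i,y_{i1}]\cup\beta$$
have intersection $\{b_i\}$. The claim and (F1) give $a_u=b_u$ for all $u$.

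Now $(b_i)\preceq P$ for every selection of links. By Lemma 2.1(a) and the selection principle, for almost all $i$ the point $b_i$ lies on every link in $V_i$. Also, for almost all $i$ it differs from all the $y_{il}$, because $\{a_i:i\in I\}^*$ misses $(\bigcup C_{il})^*$. Hence the $k_i$ points $y_{il}$ lie in different components of $V_i\setminus\{b_i\}$. ∎

### The plane set

We use a noncompact version of the rigid curve of de Groot and Wille [GW]. A *$k$-flower* is a union of $k$ open triangles, its *petals*, whose closures pairwise meet exactly in a common vertex, its *centre*.

Enumerate a base of the plane as $(O_k)_{k\ge3}$. Recursively choose $k$-flowers $F_k$, with centres $c_k$, diameters less than $1/k$, and pairwise disjoint closures. Require $\overline{F_k}\subseteq O_k$ unless $O_k\subseteq\bigcup_{j<k}\overline{F_j}$. Put
$$X_0=\mathbb R^2\setminus\bigcup_{k\ge3}F_k.$$
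This set is closed and contains the boundaries of all petals. In the exceptional case $O_k$ misses $X_0$, so the centres are dense in $X_0$.

*Connectedness.* Choose one point in each petal, and let $\Pi$ be the countable set of chosen points. Projecting each petal radially from its chosen point onto its boundary defines a retraction $r:\mathbb R^2\setminus\Pi\to X_0$. It is continuous because the diameters of the petals tend to zero, and it moves points by less than $1$.

A connected open plane set remains path connected when a countable set is removed. So $\mathbb R^2\setminus\Pi$ is connected and locally connected, and therefore so is its retract $X_0$. Clearly $X_0$ is unbounded.

*Orders.* For $x\in X_0$, let $\tau(x)$ be the closure of $r^{-1}(x)$. It consists of $x$ and $k(x)$ segments issuing from $x$. Here $k(c_k)=k$, and $k(x)\le1$ at all other points.

Given a connected open neighbourhood $W$ of $x$ in $X_0$, take a small open disc $\Delta$ about $x$ with $r(\Delta\setminus\Pi)\subseteq W$. The set $\Delta\setminus(\tau(x)\cup\Pi)$ has $\max(1,k(x))$ components. Their images under $r$ lie in $W\setminus\{x\}$ and cover $(\Delta\cap X_0)\setminus\{x\}$. So $\operatorname{ord}(x)\le\max(1,k(x))$.

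At $c_k$, the $k$ segments meet $X_0$ only at $c_k$, and each sector between them contains sides of petals. Hence
$$\operatorname{ord}(c_k)=k,\qquad\operatorname{ord}(x)=1\ \text{ for all other }x\in X_0.$$

*Thickness.* For finite $F\subseteq X_0$, the set $\tau(F)=\bigcup_{x\in F}\tau(x)$ is a finite disjoint union of polygonal trees, each of diameter less than $1$. Given a compact $K\subseteq X_0$, take a closed disc $\Delta\supseteq r^{-1}(K)$. Let $x\in X_0\setminus F$ have distance greater than $1$ from $\Delta$.

The union of $\Delta$ and the trees meeting it does not separate $x$ from infinity. Nor does any remaining tree. These compact sets are pairwise disjoint, so by Janiszewski's theorem $x$ lies in the unbounded component $\Lambda$ of $\mathbb R^2\setminus(\Delta\cup\tau(F))$. Then $r(\Lambda\setminus\Pi)$ is an unbounded connected subset of $X_0\setminus(K\cup F)$ containing $x$. Thus $X_0$ is thick.

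The same argument shows that no finite set disconnects $X_0$. It also shows that $X_0$ is *one-ended*: the complement of each compact set has a component whose complement is bounded.

*Rigidity.* Let $\Psi$ be an autohomeomorphism of $X_0^*$, and let $(a_i)$ be a divergent sequence of distinct centres. Proposition 4.1 gives $(b_i)$ with $\Psi(a_u)=b_u$ and $\operatorname{ord}(b_i)\ge\operatorname{ord}(a_i)$ for almost all $i$.

Apply the proposition to $\Psi^{-1}$ and $(b_i)$. By Lemma 2.1(a), the resulting sequence almost equals $(a_i)$, so the reverse inequality also holds. Thus $\operatorname{ord}(b_i)=\operatorname{ord}(a_i)$, and hence $b_i=a_i$, for almost all $i$.

So $\Psi$ fixes all the points $a_u$. As the sequence varies, these points form a dense subset of $X_0^*$, by (F2). Therefore $\Psi$ is the identity.

### Countable groups

Let $G$ be a countable discrete group, and let $(s_n)$ list each element infinitely often. Choose a divergent sequence $p_0,q_0,p_1,q_1,\ldots$ of distinct points of order $1$ in $X_0$. Form $X$ from $G\times X_0$ by identifying $(g,p_n)$ with $(gs_n,q_n)$ for all $g$ and $n$.

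Then $X$ is a connected space on which $G$ acts freely and properly by left multiplication. A compact set meets only finitely many sheets, and any two sheets have unbounded intersection. The properties of $X_0$ proved above therefore show that $X$ is thick and one-ended.

Call the points $(g,c_k)$ *marks*. The identified points have order $2$, so the marks are exactly the points of order at least $3$. Two marks have the same order exactly when they lie in the same orbit.

By freeness and Lemma 2.1(a), $G$ acts faithfully on $X^*$. Let $\Psi$ be any autohomeomorphism of $X^*$. For each infinite closed discrete set $D$ of marks, the rigidity argument gives a function $\gamma_D:D\to G$, unique modulo finite sets, such that $a\mapsto\gamma_D(a)a$ induces $\Psi|D^*$. The same holds for $\Psi^{-1}$.

Choose a family of open sets $U_i$, each with closure disjoint from its nontrivial translates, and continua $A_i\subseteq U_i$ whose interiors are nonempty and cover $X$. We claim that $\gamma_D$ is constant on $D\cap A_i$ for almost all $i$.

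If not, thin the counterexamples so that $U$ is discrete, and obtain $A\preceq B\preceq V\preceq U$ from Theorem 3.4. For every selection of marks $z_i\in V_i$, the statement for $\Psi^{-1}$ and Lemma 2.1(a) give $z_i\in G\overline{U_i}$ for almost all $i$. Marks are dense, so $V_i\subseteq G\overline{U_i}$ for almost all $i$. By connectedness, $V_i$ then lies in a single translate $g_i\overline{U_i}$. But for almost all $i$, every $a\in D\cap A_i$ satisfies $\gamma_D(a)a\in B_i$, and so $\gamma_D(a)=g_i$. This contradiction proves the claim.

Take $D$ to meet every nonempty set $\operatorname{int}A_i\cap\operatorname{int}A_j$. By the claim, outside a compact set $\gamma_D$ extends to a locally constant function. One-endedness makes $\gamma_D$ almost equal to a constant $g$. Enlarging $D$ does not change $g$. So $\Psi$ agrees with the action of $g$ on a dense subset of $X^*$, and hence everywhere. This proves Theorem A. ∎

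## 5. Proof of Theorem B

Let $n=\dim M$. We first note that $\dim M^*=n$. The upper bound follows from $\dim\beta M=n$. For the lower bound, take an infinite discrete family $Q$ of $n$-cells. The natural map $Q_I^*\to[0,1]^n$ is essential. Otherwise a map into the boundary sphere witnessing inessentiality would extend over almost all $Q_i$, giving maps from a cube to its boundary that are arbitrarily close to the identity on the boundary.

It follows that $\dim N=n$. So both manifolds are thick, and Corollary 3.5 applies in both directions.

We use two theorems of geometric topology. A map $F:S^n\to\Sigma$ into a metric space is a *$\delta$-equivalence* if there is a map $G:\Sigma\to S^n$ with two homotopies: $FG\simeq\mathrm{id}$, whose tracks have diameter less than $\delta$, and $GF\simeq\mathrm{id}$, whose tracks have $F$-images of diameter less than $\delta$.

**The $\alpha$-approximation theorem, for spheres.** If $\Sigma$ is a metric space homeomorphic to $S^n$ and $\eta>0$, there is $\delta>0$ such that every $\delta$-equivalence $S^n\to\Sigma$ is $\eta$-close to a homeomorphism. This is due to Chapman and Ferry [ChF] for $n\ge5$, to Au and to Ferry and Weinberger [FW] for $n=4$, and to Jakobsche [J1, J2] for $n=2,3$.

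**The Edwards–Kirby theorem** (a standard form of [EK, Theorem 5.1]). Let $C\subseteq U\subseteq M$, with $C$ compact and $U$ open, and let $\eta>0$. Every embedding $U\to M$ sufficiently close to the inclusion agrees on $C$ with a homeomorphism of $M$ that is compactly supported in $U$ and $\eta$-close to the identity.

We approximate $\Psi$ by embeddings on charts and then glue these embeddings.

### A Euclidean lemma

Write $\mathbb B(x,r)$ for a closed Euclidean ball, and put $\mathbb B_r=\mathbb B(0,r)$.

**Lemma 5.1.** *For every $\eta>0$ there is $\delta>0$ with the following property. Let $P\subseteq\mathbb R^n$ be compact, let $f:P\to\mathbb R^n$ and $g:\mathbb B_4\to P$ be continuous, and put $P_r=f^{-1}(\mathbb B_r)$. Suppose that:*

1. *$|f|>3$ on $\partial P$;*
2. *$|fg(x)-x|\le\delta$ on $\mathbb B_4$;*
3. *there is a homotopy $H_t:P_3\to P$ from the inclusion to $gf$ with $|fH_t-f|\le\delta$;*
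4. *some closed Euclidean ball $\Delta$ satisfies $P_0\subseteq\Delta\subseteq P_{3/2}$.*

*Then there is an embedding $h:\operatorname{int}\mathbb B_1\to P$ with $|fh(x)-x|<\eta$ for all $x$.*

*Proof.* Assume $\eta<1$ and $\delta<1/20$, and regard $P$ as a subset of $S^n$. Put $\rho=\min(|f|,3)$ on $P$ and $\rho=3$ elsewhere. This function is continuous by (1). Let $E_t=\{\rho\ge t\}$.

For $3/2<t\le2$, the set $E_t$ is contractible in $E_{t-2\delta}$. To see this, define $R:\{\rho>0\}\to E_{t-2\delta}$ by
$$R(y)=\begin{cases}y,&\rho(y)\ge t,\\ H_{(t-\rho(y))/\delta}(y),&t-\delta\le\rho(y)\le t,\\ g\bigl((t-\delta)f(y)/|f(y)|\bigr),&0<\rho(y)\le t-\delta.\end{cases}$$
By (4), $E_t\subseteq S^n\setminus\Delta\subseteq\{\rho>0\}$. Now compose a contraction of $S^n\setminus\Delta$ with $R$.

Let $q:\mathbb R^n\to\Sigma$ collapse $\{|x|\ge2\}$ to a point $\ast$, and give the sphere $\Sigma$ the quotient metric. Define $F:S^n\to\Sigma$ to be $qf$ on $P$ and $\ast$ elsewhere.

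Define $G$ on $q(\mathbb B_{2-\delta})$ by $Gq=g$. Its boundary values lie in $E_{2-2\delta}$, so it extends over the remaining $n$-cell of $\Sigma$ with values in $E_{2-4\delta}$. Then $FG$ is within $5\delta$ of the identity. Since $\Sigma$ is a compact ANR, $FG$ is homotopic to the identity with tracks that are uniformly small as $\delta\to0$.

To join the identity to $GF$, use $H$ on $P_{2-\delta}$. On $E=E_{2-\delta}$, the homotopy is then prescribed on the closed set
$$(E\times\{0,1\})\cup(\{\rho=2-\delta\}\times[0,1]),$$
with values in $E_{2-4\delta}$. This prescribed map is null-homotopic in the open set $\Omega=\{\rho>2-7\delta\}$. By Borsuk's homotopy extension theorem, it extends to a map $E\times[0,1]\to\Omega$. All the resulting tracks have $F$-images of diameter at most $14\delta$.

For small $\delta$, the $\alpha$-approximation theorem gives a homeomorphism $\Theta$ at distance less than $\eta$ from $F$. Take $h=\Theta^{-1}q$ on $\operatorname{int}\mathbb B_1$. ∎

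### Approximation on charts

A *chart family* is a family of open sets, each identified with $\mathbb R^n$. Let $(M_i)$ and $(N_i)$ be chart families in $M$ and $N$. Euclidean balls with index $i$ are taken in the appropriate $i$th chart.

**Lemma 5.2.** *Let $P_i\subseteq N_i$ and $Q_i\subseteq M_i$ be compact, with $P\preceq Q$, and let $\delta_i>0$. There are continuous maps $f_i:P_i\to M_i$ and numbers $\lambda_i>0$ such that*
$$(\mathbb B(y_i,\lambda_i))\preceq(\mathbb B(f_i(y_i),\delta_i))$$
*for every selection $y_i\in P_i$. The same holds with $M$ and $N$ interchanged.*

*Proof.* Cover $Q_i$ by finitely many balls $\mathbb B(x_{ik},\delta_i/4)$. Corollary 3.5 gives compact sets $C_{ik}$ and open sets $V_{ik}\supseteq C_{ik}$ in $N$ with
$$(\mathbb B(x_{ik},\delta_i/4))\preceq(C_{ik})\preceq(V_{ik})\preceq(\mathbb B(x_{ik},\delta_i/3)).$$
By Lemma 2.1, for almost all $i$ the sets $C_{ik}$ cover $P_i$, and $V_{ik}\cap V_{il}\ne\emptyset$ implies $|x_{ik}-x_{il}|\le2\delta_i/3$.

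Put $f_i=\sum_k\rho_{ik}x_{ik}$, where $(\rho_{ik})_k$ is a partition of unity on $P_i$ subordinate to $(V_{ik})_k$. Choose $\lambda_i$ so that each ball $\mathbb B(y,\lambda_i)$ with $y\in P_i$ lies in some $V_{ik}$. For such a $k$ we have $\mathbb B(x_{ik},\delta_i/3)\subseteq\mathbb B(f_i(y),\delta_i)$, which gives the conclusion. ∎

**Lemma 5.3.** *Suppose that $(M_i)\preceq(Q_i)$ for some compact sets $Q_i\subseteq N_i$, and let $\eta_i>0$. There are embeddings $h_i$ of the open unit ball of $M_i$ into $N_i$ such that $(h_i(x_i))\preceq(\mathbb B(x_i,2\eta_i))$ for every selection $(x_i)$.*

*Proof.* We suppress the index $i$. All numbers may depend on $i$, points denote arbitrary selections, and conclusions hold for almost all $i$. We use Lemma 2.1(a),(b) and the selection principle throughout.

Corollary 3.5 gives compact sets $C,C'$ and open sets $V\supseteq C$, $V'\supseteq C'$ in $N$ with
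$$\mathbb B_4\preceq C\preceq V\preceq\mathbb B_5,\qquad\{0\}\preceq C'\preceq V'\preceq\mathbb B_1.$$
Put $P=\overline V$. Then $V'\subseteq C\subseteq P\subseteq Q$.

Apply Lemma 5.2 to $\{0\}\preceq C'$, with a radius so small that every ball of that radius meeting $C'$ lies in $V'$. We get a ball $\Delta$ and $s>0$ with $\mathbb B_s\preceq\Delta$. The ball $\Delta$ meets $C'$, so $\Delta\subseteq V'\subseteq P$ and
$$\mathbb B_s\preceq\Delta\preceq\mathbb B_1.$$

Choose $\delta\le\min(s,\eta,1/2)$ so that $3\delta$ serves for $\eta$ in Lemma 5.1. Three successive applications of Lemma 5.2 give continuous maps $f,g,f'$ and positive numbers $\lambda,\mu,\kappa$ with
$$\begin{aligned}\mathbb B(y,\lambda)&\preceq\mathbb B(f(y),\delta)&&(y\in P),\\ \mathbb B(x,\kappa)&\preceq\mathbb B(g(x),\mu)&&(x\in\mathbb B_4),\\ \{y\}&\preceq\mathbb B(f'(y),\kappa)&&(y\in P).\end{aligned}$$
Here we choose $\mu\le\lambda$ so that every $\mu$-ball meeting $C$ lies in $V$, and we take $\kappa\le\delta$. We now check the hypotheses of Lemma 5.1, with $3\delta$ in place of $\delta$.

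(1) If $|f(y)|\le3$, then $\{y\}\preceq\mathbb B_4\preceq C$. So $y\in C\subseteq\operatorname{int}P$.

(2) For $x\in\mathbb B_4$, the ball $\mathbb B(g(x),\mu)$ meets $C$ and hence lies in $P$. Moreover, $\{x\}\preceq\mathbb B(g(x),\mu)\preceq\mathbb B(fg(x),\delta)$, so $|fg(x)-x|\le\delta$.

(3) Suppose $|f(y)|\le3$. Then $|f'(y)-f(y)|\le2\delta$, so $f'(y)\in\mathbb B_4$. Also $\{y\}\preceq\mathbb B(gf'(y),\mu)$. The segment from $y$ to $gf'(y)$ therefore lies in $P\cap\mathbb B(y,\lambda)$. Each point $z$ on it satisfies both $\{z\}\preceq\mathbb B(f(y),\delta)$ and $\{z\}\preceq\mathbb B(f(z),\delta)$, so $|f(z)-f(y)|\le2\delta$. Follow this segment by the $g$-image of the segment from $f'(y)$ to $f(y)$. This defines the required homotopy, with error at most $3\delta$.

(4) If $f(y)=0$, then $\{y\}\preceq\mathbb B_s\preceq\Delta$, so $y\in\Delta$. If $y\in\Delta$, then $\mathbb B(f(y),\delta)$ meets $\mathbb B_1$, so $|f(y)|\le3/2$.

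Lemma 5.1 now gives an embedding $h$, and $\{h(x)\}\preceq\mathbb B(fh(x),\delta)\subseteq\mathbb B(x,2\eta)$. ∎

### Gluing

Let $d$ be the metric on $M$. A *gauge* is a $\frac12$-Lipschitz function $\varepsilon:M\to(0,1]$. Every function that is locally bounded below by positive constants dominates a gauge. Let $D_\varepsilon(x)$ be the closed $d$-ball of radius $\varepsilon(x)$ about $x$. "Eventually" will mean outside some compact subset of $M$.

An *$\varepsilon$-lifting on* an open set $O\subseteq M$ is an embedding $h:O\setminus K\to N$, for some compact $K$, such that:

- a subset of the domain is bounded if and only if its image is bounded;
- $(h(x_j))\preceq(D_\varepsilon(x_j))$ for every divergent sequence in the domain.

Such a map is open, by invariance of domain.

**Lemma 5.4.**

(a) *If $h,h'$ are maps satisfying the two conditions above, then eventually $h(x)=h'(x')$ implies $d(x,x')\le4\varepsilon(x)$.*

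(b) *Let $C\subseteq O$, with $C$ closed and $O$ open. For sufficiently small $\varepsilon$, if $h$ is an $\varepsilon$-lifting on $O$ and $h'$ is any $\varepsilon$-lifting, then eventually $h'(x)\in\operatorname{ran}h$ for $x\in C\cap\operatorname{dom}h'$.*

*Proof.* (a) By Lemma 2.1(b), eventually $D_\varepsilon(x)$ meets $D_\varepsilon(x')$. Hence $d(x,x')\le2\varepsilon(x)+d(x,x')/2$.

(b) Choose closed sets $C_1,C_2\subseteq O$ with $C\subseteq\operatorname{int}C_1$ and $C_1\subseteq\operatorname{int}C_2$. Take $\varepsilon$ so small that each $D_\varepsilon(x)$ with $x\in C$ lies in a continuum of diameter at most $1$ inside $\operatorname{int}C_1$. Require also that $D_\varepsilon(z)$ miss $C_1$ for $z\in\partial C_2$.

Suppose that $(x_j)$ is a divergent sequence of counterexamples. After thinning, Theorem 3.4 gives continua $B_j\subseteq N$ with $(D_\varepsilon(x_j))\preceq(B_j)$ and $(\bigcup B_j)^*\subseteq C_1^*$. Almost every $B_j$ contains both $h(x_j)$ and $h'(x_j)$.

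For a large compact $K$, the set $h(C_2\setminus\operatorname{int}K)$ is closed in $N$. Almost every $B_j$ meets both this set and its complement, and so meets its boundary. Thus almost every $B_j$ contains a point $h(z_j)$ with $z_j\in\partial C_2$, and $(z_j)$ diverges. The nonempty set $\{h(z_j):j\}^*$ then lies in both $C_1^*$ and $(\bigcup D_\varepsilon(z_j))^*$. These sets are disjoint by (F1), a contradiction. ∎

Call a closed subset of $M$ *good* if it has an open neighbourhood that carries an $\varepsilon$-lifting for every gauge $\varepsilon$.

**Lemma 5.5.** *If $C,C'$ are good and $C'$ is the union of a discrete family of compact sets, then $C\cup C'$ is good.*

*Proof.* Let $O,O'$ be witnessing neighbourhoods. We may assume that $O'$ is the union of a discrete family of open sets. Choose open sets $O_1,O_2,O_3$ with
$$C\subseteq O_1,\quad\overline{O_1}\subseteq O_2,\quad\overline{O_2}\subseteq O_3,\quad\overline{O_3}\subseteq O,$$
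and choose $O_1',O_2',O_3'$ similarly for $C'$. Given $\varepsilon$, shrink it so that $x\in O_1$ and $d(x,x')\le4\varepsilon(x)$ imply $x'\in O_2$.

For a small gauge $\delta\le\varepsilon/4$, take $\delta$-liftings $h$ on $O$ and $h'$ on $O'$. By Lemma 5.4, the embedding $e=h'^{-1}h$ is eventually defined on $O_3\cap O_3'$ and eventually satisfies $d(x,e(x))\le4\delta(x)$.

Apply the Edwards–Kirby theorem separately in almost every member of the discrete family. If $\delta$ was chosen small enough, this gives a homeomorphism $H$ of $M$, supported in $O'$, that eventually equals $e$ on $O_2\cap O_2'$ and satisfies $d(x,H(x))\le\varepsilon(x)/4$.

Since $D_\delta(H(x))\subseteq D_\varepsilon(x)$, the map $h'H$ is an $\varepsilon$-lifting on $O'$. It eventually agrees with $h$ on $O_2\cap O_2'$. Hence $h|O_1\cup(h'H)|O_1'$ is eventually a well-defined continuous open map. It satisfies both lifting conditions, by Lemma 2.1(c).

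It is also eventually injective. Suppose $h(x)=h'H(x')$, with $x\in O_1$ and $x'\in O_1'$ sufficiently far out. Lemma 5.4(a) gives $x'\in O_2$. Then $h(x)=h(x')$, and so $x=x'$. ∎

### Completion of the proof

*$M$ is good.* Choose a chart family $(N_k)$ in $N$, and compact sets $Q_k'\subseteq\operatorname{int}Q_k\subseteq Q_k\subseteq N_k$ such that the $Q_k'$ cover $N$. Corollary 3.5 for $\Psi^{-1}$ gives a family of open sets $W_k$ that eventually covers $M$, with $W\preceq Q$.

By Ostrand's theorem, $M$ is eventually covered by compact sets $C_i\subseteq O_i$, where $(O_i)$ is a finite union of discrete families of nonempty open sets. We may arrange that each $O_i$ lies in the open unit ball of a chart $M_i$ of diameter at most $1$, contained in some $W_{k(i)}$. Then $(M_i)$ is a chart family, the map $i\mapsto k(i)$ is finite-to-one, and $(M_i)\preceq(Q_{k(i)})$.

Fix one of the discrete families and a gauge $\varepsilon$. Apply Lemma 5.3 with $\eta_i$ so small that $\mathbb B(x,2\eta_i)\subseteq D_\varepsilon(x)$ for all $x$ in the unit ball of $M_i$. The map $\bigcup_ih_i|O_i$ is continuous and open, and it satisfies both lifting conditions by Lemma 2.1(c). If $\varepsilon$ is small compared with the distances between the $O_i$, it is eventually injective by Lemma 5.4(a).

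So the union of the corresponding $C_i$ is good. Finitely many applications of Lemma 5.5 show that $M$ carries an $\varepsilon$-lifting for every gauge $\varepsilon$.

*Small liftings induce trivial homeomorphisms.* Take $\varepsilon$ so small that each $D_\varepsilon(x)$ lies in a continuum of diameter at most $1$. Let $h$ be an $\varepsilon$-lifting on $M$. For a large compact $K$, put
$$Z=N\setminus h(M\setminus K),\qquad Z'=h(M\setminus\operatorname{int}K).$$
These closed sets cover $N$ and have compact intersection. So $Z^*$ and $Z'^*$ are complementary clopen sets.

If $Z^*\ne\emptyset$, it contains $\{x_j:j\}^*$ for some divergent sequence in $M$. After thinning, choose a discrete family of continua $A_j\supseteq D_\varepsilon(x_j)$. The continuum $A_u$ contains both $x_u\in Z^*$ and $u\text{-}\lim h(x_j)\in Z'^*$, which is impossible. Hence $Z$ is compact, and $h:M\setminus K\to N\setminus Z$ induces a trivial homeomorphism $h^*$.

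*Agreement on $\mathcal F$.* Enumerate $\mathcal F$ as $(f_m)$. Choose bounded continuous functions $a_m$ on $M$ and $b_m$ on $N$ that induce $f_m\circ\Psi$ and $f_m$, respectively. By uniform continuity on compact sets and diagonalization, we can take the gauge $\varepsilon$ above so small that, for each $m$, the oscillation of $a_m$ on $D_\varepsilon(x)$ tends to zero as $x\to\infty$.

Let $(x_j)$ be divergent and let $u$ be a free ultrafilter. The point $u\text{-}\lim h(x_j)$ lies in $(D_\varepsilon(x_j))_u$, and the extension of $a_m$ is constant on this set. Therefore
$$u\text{-}\lim b_m(h(x_j))=u\text{-}\lim a_m(x_j).$$
So $b_m\circ h-a_m$ vanishes at infinity. This says that $f_m\circ h^*=f_m\circ\Psi$ for every $m$, and proves Theorem B. ∎
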